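\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}
\title{Universality of the excursion decomposition of the 2D continuum GFF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the excursion decomposition of the 2D Gaussian free field (GFF) is the scaling limit of the sign clusters of non-Gaussian height functions. Consider a real- or integer-valued gradient model with an even convex potential and a Gaussian upper bound on its fluctuations. If the field converges to the GFF in one domain, then its FK sign clusters converge to the clusters of the critical Brownian loop soup, together with their measures and signs. This applies to the Ginzburg--Landau models. We prove the same for the ordinary sign clusters of Lipschitz functions on the triangular lattice, and deduce that the outermost loops of the loop $O(2)$ model converge to CLE$_4$ for all $x\in[1/\sqrt2,1]$. The main idea is that the FKG property leaves a trace in the limit which can replace the Markov property.
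\end{abstract}

\maketitle

\section{Introduction}

Many planar height functions are known to converge to the continuum Gaussian free field (GFF), see e.g.\ \cite{NS,Mil1,DKLM,OAI1}. The limit has a rich geometry. Its level lines are SLE$_4$ curves \cite{SS2}. Moreover, Aru, Lupu and Sep\'ulveda \cite{ALS3} showed that it splits canonically into signed measures carried by disjoint clusters. These have the law of the clusters of a critical Brownian loop soup, and the outermost ones are bounded by a CLE$_4$.

One expects this geometry to be as universal as the field. However, convergence as a distribution concerns only macroscopic averages, and a priori says nothing about connectivity. The convergence of sign clusters in \cite{ALS3} is for the metric graph GFF, which is Gaussian in every subdomain and has an exact loop soup representation. Here we show that for convex gradient models the geometry does follow from the convergence of the field.

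Let $D\subset\C$ be a bounded simply connected domain with $C^2$ boundary. Let $\Phi$ be the zero boundary GFF in $D$, with covariance $G_D(z,w)\sim\frac1{2\pi}\log|z-w|^{-1}$, so that the height gap is $2\lambda=\sqrt{\pi/2}$. We write $(C_k,\nu_k,\sigma_k)_{k\ge1}$ for the clusters, measures and signs of its excursion decomposition.

On the discrete side, take the square or the triangular lattice with mesh $\delta$. Let $\Lambda=\Lambda_\delta\subset D$ be a set of vertices whose complement is connected and converges to $\C\setminus D$ in the Hausdorff sense. Heights take values in $\cH=\R$ or $\cH=c\Z$. The potential $V:\cH\to\R\cup\{\infty\}$ is even and convex, and tends to infinity. The height function $h=h_\delta$ vanishes outside $\Lambda$ and has density proportional to
\[
\prod_{u\sim v}e^{-V(h_u-h_v)} .
\]
We extend $h$ as a constant on each Voronoi cell, and identify sets of vertices with unions of these cells. Any normalizing constant is absorbed into $V$ and $c$.

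Such a model has an FK representation at each level $t\in\cH$ \cite{She,CP,LO}. Take i.i.d.\ uniform variables $Y_e$ on the edges. Call $uv$ \emph{$t$-open} if $h_u-t$ and $h_v-t$ are both positive or both negative, and
\[
Y_{uv}>\exp\big(V(h_u-h_v)-V(h_u+h_v-2t)\big).
\]
The \emph{sign clusters} $C^\delta$ are the components of $\{h\ne0\}$ in the graph of $0$-open edges. Each has a sign $\sigma^\delta$ and a measure $\nu^\delta=|h|\1_{C^\delta}dz$, and $h=\sum\sigma^\delta\nu^\delta$. For the discrete GFF they are the sign clusters of the metric graph \cite{Lup1}. For integer Lipschitz functions they are the ordinary components of $\{h>0\}$ and $\{h<0\}$. For $t>0$, let $\cC_t$ consist of $\Lambda^c$ and the vertices joined to it by $t$-open edges, and let $W_t$ be its complement.

We say that \emph{the sign clusters converge to the excursion decomposition} if, in every coupling where $h_\delta\to\Phi$ in probability, they can be labelled so that the following hold.
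\begin{enumerate}
\item For each $k$ we have $(C_k^\delta,\nu_k^\delta,\sigma_k^\delta)\to(C_k,\nu_k,\sigma_k)$ in probability, in the Hausdorff topology for the sets and the weak topology for the measures.
\item Fix $\eps>0$. With probability tending to $1$ as $\delta\to0$ and then $n\to\infty$, every sign cluster of diameter at least $\eps$ that has a point at distance at least $\eps$ from $\partial D$ has a label at most $n$.
\end{enumerate}

We use the following Gaussian upper bound, where $G_W$ is the Green's function of the random walk killed outside $W$. For some $K$ independent of $\delta$, and all real $(f_v)$,
\begin{equation}\tag{G}\label{G}
\E\exp\Big(\sum_{v\in W}f_v(h_v-t)\Big)\le\exp\Big(K\sum_{u,v\in W}f_uG_W(u,v)f_v\Big).
\end{equation}
This is required for $(W,t)=(\Lambda,0)$, and for $W=W_t$, $t>0$, conditionally on $(\cC_t,h|_{\cC_t})$. The constant $K$ need not be sharp.

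\begin{thm}[Universality of the excursion decomposition]\label{t:main}
Assume that $h_\delta\to\Phi$ in law as a distribution in $D$, and that \eqref{G} holds. Then the sign clusters converge to the excursion decomposition. Moreover, for each positive $t\in\cH$, the set $\cC_t\cap\ov D$ converges jointly with the field to the first passage set of $\Phi$ of level $t$.
\end{thm}

\begin{thm}[Ginzburg--Landau and discrete Gaussian models]\label{t:GL}
Condition \eqref{G} holds if $\cH=\R$ and $V$ is uniformly convex, and also if $\cH=c\Z$ and $V$ is quadratic. In particular, let $D$ be smooth and $\Lambda_\delta=D\cap\delta\Z^2$. For every even $V\in C^2(\R)$ with $V''$ Lipschitz and bounded away from $0$ and $\infty$, the conclusions of Theorem \ref{t:main} hold after multiplying $h$ by a constant.
\end{thm}

Our last theorem concerns a hard-constraint model, for which we do not know \eqref{G}. Fix $x\in[1/\sqrt2,1]$. Let $H$ be an integer-valued function on the triangular lattice that vanishes outside $\Lambda$ and differs by at most one between neighbours. Give it weight $x$ for each edge along which it changes. Its level lines form the loop $O(2)$ model with edge weight $x$ on the hexagonal lattice. Let $\Lambda_\delta$ consist of the hexagons enclosed by, but not adjacent to, a simple cycle in $D$. Assume that these cycles converge uniformly to $\partial D$ as parametrized curves, and eventually enclose each compact subset of $D$. By \cite[Theorem 1.2]{OAI1}, there is a constant $c=c(x)>0$ such that $h=cH$ converges in law to $\Phi$.

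\begin{thm}[Lipschitz functions and the loop $O(2)$ model]\label{t:lip}
For every $x\in[1/\sqrt2,1]$ the following hold.
\begin{enumerate}
\item The components of $\{h>0\}$ and $\{h<0\}$ converge to the excursion decomposition.
\item The constant $c(x)$ equals $2\lambda=\sqrt{\pi/2}$.
\item With probability tending to one, $C_k^\delta$ is outermost if and only if $C_k$ is. In that case its outer boundary converges to that of $C_k$ in the Hausdorff distance. Thus the outermost loops of the loop $O(2)$ model converge to CLE$_4$.
\end{enumerate}
\end{thm}

We add some remarks on these results and their proofs.
\begin{enumerate}[i.]
\item A single contour line was shown to converge to SLE$_4$ for the discrete GFF in \cite{SS1}, for Ginzburg--Landau models in \cite{Mil2}, and for real Lipschitz functions in \cite{OAI3}. Whole families of clusters or loops have been identified for the metric graph GFF \cite{Lup2,ALS2,ALS3}, double random currents \cite{DLQ}, the $q=4$ random-cluster model \cite{ADHLM} and Ashkin--Teller currents \cite{OAI2}. Each of these works is specific to its model.
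\item The usual way to show that a limiting set is local is to prove convergence of the field in the rough random domains that the set leaves behind. We never do this. We show instead that the conditional probability of an increasing event, given $\Phi$, is increasing in $\Phi$ (Proposition \ref{p:mon}). For a monotone set, the Markov property then follows from a single first moment identity (Proposition \ref{p:loc}).
\item Convergence to CLE$_4$ in Theorem \ref{t:lip} is the case $n=2$ of the standard conjecture for the loop $O(n)$ model \cite{KN}. Macroscopic loops were established in \cite{DGPS,GM,GL}. The preprint \cite{OAI1}, on which Theorem \ref{t:lip} relies, makes no claim about the loops and leaves open whether $c(x)$ depends on $x$.
\item For the integer-valued GFF, Theorem \ref{t:main} is conditional: it applies at any temperature at which the zero boundary field converges to the GFF.
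\item The final comparison of second moments in Section \ref{s:exc} is taken from the uniqueness proof of \cite{ALS3}. Observing a field through white noise, as in Section \ref{s:mon}, is the device behind stochastic localization \cite{Eld}. Lemma \ref{l:good} is a variant of the multiscale estimates of \cite{MQ,GwM}.
\end{enumerate}

Section \ref{s:pre} collects preliminaries. We prove monotonicity in Section \ref{s:mon}, the convergence of first passage sets in Section \ref{s:fps}, and Theorems \ref{t:main} and \ref{t:GL} in Section \ref{s:exc}. Section \ref{s:lip} treats Lipschitz functions, and Section \ref{s:further} lists what remains open.

\section{Definitions and preliminaries}\label{s:pre}

\subsection{Local sets of the GFF}
All fields are extended by zero to a large square. A random closed set $A$ is \emph{local} if $\Phi=\Phi_A+\Phi^A$, where $\Phi_A$ is harmonic off $A$ and, given $(A,\Phi_A)$, the field $\Phi^A$ is a GFF in $D\setminus A$. We write $G_A$ for the Green's function of $D\setminus A$, and call the components of $D\setminus A$ the \emph{holes} of $A$.

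\begin{lemma}[Lemma 3.9 of \cite{SS2}]\label{l:SS}
Suppose that for every open $U\subset D$, the conditional probability $\P(A\cap U=\emptyset\mid\Phi)$ does not depend on the projection of $\Phi$ on $H_0^1(U)$. Then $A$ is local.
\end{lemma}

\begin{thm}[First passage sets \cite{ALS1,ALS2}]\label{t:fps}
For $a>0$ there is a unique connected local set $\A^a=\A^a(\Phi)$ containing $\partial D$ such that $a-\Phi_{\A^a}$ is a positive measure carried by $\A^a$. It is a function of $\Phi$ and has zero area. Seen from any of its holes, $\partial D$ has zero harmonic measure.
\end{thm}

This is the set $\A_{-a}$ of \cite{ALS1} for the field $-\Phi$. The last property holds because $\A^a$ contains a Poisson process of Brownian excursions \cite{ALS2}, and these surround a given boundary point at arbitrarily small scales.

\begin{thm}[Excursion decomposition \cite{ALS3}]\label{t:exc}
The triples $(C_k,\nu_k,\sigma_k)$ are functions of $\Phi$, and $\Phi=\sum\sigma_k\nu_k$. The signs are i.i.d.\ and independent of the rest. The $C_k$ are disjoint connected compact subsets of $D$ with diameters tending to $0$, and $C_k$ is the support of $\nu_k$. Let $\mathbb B_m$ be the closed union of the clusters of the first $m$ generations. It is a connected local set of zero area containing $\partial D$. The field $\Phi_{\mathbb B_m}$ is the sum of the corresponding $\sigma_k\nu_k$, and has finite total variation.
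\end{thm}

The statements on $\mathbb B_m$ come from the construction in \cite[Section 3]{ALS3}. The next theorem is used only in Section \ref{s:lip}.

\begin{thm}[Two-valued sets \cite{ASW,AS,ALS1}]\label{t:tvs}
If $a<2\lambda$, then with positive probability a hole of $\A^a$ touches $\partial D$. If $a\ge2\lambda$, the holes of the two-valued set $\A_{-a,a}$ are the maximal ones among the holes of $\A^a(\Phi)$ and of $\A^a(-\Phi)$. Each comes from exactly one of these two sets, which determines its label $\pm a$. Their closures are disjoint and contained in $D$. The labels are independent given $\A_{-a,a}$ if and only if $a=2\lambda$. In that case the boundaries of the holes form a CLE$_4$, and they are the outer boundaries of the outermost $C_k$.
\end{thm}

\subsection{The metric graph GFF}
As an auxiliary tool we use metric graph GFFs $\phi=\phi_n$ on square lattice approximations of $D$, coupled so that $\phi_n\to\Phi$.
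\begin{enumerate}[(M1)]
\item The set of points joined to the boundary by a path in $\{\phi\le a\}$, and its Markov decomposition, converge in probability to those of $\A^a$ \cite{ALS2}. The sign clusters, ordered by diameter, converge with their signs to the $C_k$ \cite[Theorem 3]{ALS3}. By absolute continuity, the same holds for $\phi_n+g$ and $\Phi+g$ when $g\in C_c^\infty(D)$.
\item Fix $\eps>0$ and a smooth curve in $D$, possibly started from $\partial D$. For some $\kappa>0$ and all large $n$, with probability at least $1-e^{-\kappa s^2}$ there is a path in $\{\phi>-s\}$ within uniform distance $\eps$ of the curve. It starts from the boundary if the curve does.
\end{enumerate}
Indeed, $\{\phi>-s\}$ contains a Poisson process of boundary excursions with intensity proportional to $s^2$ \cite{ALS2}, and the excursion measure converges to the Brownian one. Property (M2) holds in an annulus as well, and by symmetry it holds for $\{\phi<s\}$. A curve with a transversal self-crossing produces a closed circuit.

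\subsection{Discrete explorations}
Write $\alpha=|h_u-t|$ and $\beta=|h_v-t|$. A $t$-closed edge has joint weight $e^{-V(\alpha+\beta)}$, whatever the signs of $h-t$ at its ends. An open edge has weight $e^{-V(\alpha-\beta)}-e^{-V(\alpha+\beta)}$ and forces equal signs. Hence, given $|h|$ and the $0$-open edges, the signs of the sign clusters are i.i.d. By convexity, $V(\alpha+\beta)-V(\alpha-\beta)$ increases with $\alpha$ and $\beta$. So for fixed $Y$, the set of $t$-open edges above $t$ increases with $h$. The set of those below $t$ decreases with $h$ and increases with $t$. In particular $\cC_t$ is a $t$-exploration in the following sense.

\begin{defn}
Let $t>0$. A \emph{$t$-exploration} is a connected set of vertices $\cC\supset\Lambda^c$, determined by $h$ and by auxiliary variables independent of $h$, with the following properties. It decreases when $h$ increases. On $\cC$ we have $h\le t$. Given $(\cC,h|_\cC)$, the law of $h-t$ on $W=\cC^c$ is symmetric.
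\end{defn}

In Sections \ref{s:mon}--\ref{s:exc} we assume that $h_\delta\to\Phi$ in law, together with the following condition.
\begin{enumerate}[(S)]
\item There are $\sigma$-algebras $\mathcal G_\delta$ and $\mathcal G_\delta$-measurable non-negative definite kernels $N_\delta$ such that $\E[e^{(h,f)}\mid\mathcal G_\delta]\le e^{(f,N_\delta f)/2}$ for all $f\in L^2$. The $N_\delta$ are tight in the norm topology of $L^2$, and $\sup_\delta\E\|N_\delta\|_{L^2}^2<\infty$.
\end{enumerate}
Condition \eqref{G} implies (S): take for $N_\delta$ a multiple of the discrete Green's function of a large square, which converges in $L^2$. Condition (S) gives $\E(h,f)^4\le C\|f\|_{L^2}^4$. Thus $h_\delta$ is tight in $H^{-2}$, and the convergence extends to all test functions in $L^2$.

We always work along a subsequence on which $h_\delta$ converges jointly with countably many other quantities, such as closed sets, measures and indicators of events. By Skorokhod's theorem we may take the convergence to be almost sure. For events $F_\delta$, we write $F$ for the event that their indicators converge to $1$, and we set $\ov F(\Phi)=\P(F\mid\Phi)$. By the Cameron--Martin theorem, an almost sure inequality between functions of $\Phi$ also holds almost surely at $\Phi+g$, for each $g\in C_c^\infty(D)$.

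\section{Monotonicity in the scaling limit}\label{s:mon}

Call a function $J$ of $\Phi$ \emph{increasing} if $J(\Phi+g)\ge J(\Phi)$ a.s.\ for every non-negative $g\in C_c^\infty(D)$. Call $F_\delta$ increasing if it is increasing in $h$ when the auxiliary variables are fixed.

\begin{prop}\label{p:mon}
If the events $F_\delta$ are increasing, then $\ov F$ is increasing.
\end{prop}

The FKG lattice condition is not preserved by taking macroscopic averages. It is preserved when one observes each height with an independent error. We first show that such an observation reveals nothing beyond $\Phi$. Let $\xi$ be an independent white noise.

\begin{lemma}\label{l:tv}
For each $m>0$, the law of $h_\delta+\xi/m$ converges in total variation to that of $\Phi+\xi/m$.
\end{lemma}

\begin{proof}
Let $(h',N')$ be an independent copy of $(h,N)$, and let $P$ be an orthogonal projection of $L^2$. Apply (S) to $h$, linearize the resulting square with a Gaussian vector of covariance $PNP$, and apply (S) to $h'$. With $q=\theta^2\|PNP\|_{L^2}\|PN'P\|_{L^2}$, we get
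\begin{equation}\label{e:det}
1\le\E\big[e^{\theta(Ph,Ph')}\mid\mathcal G,\mathcal G'\big]\le\det(1-\theta^2PNPN'P)^{-1/2}\le e^{q}\qquad\text{if }q\le1/2 .
\end{equation}
The lower bound is Jensen's inequality, as $h$ is conditionally centred.

Let $\Pi_n$ be finite rank projections that increase to the identity. Fix $\eps>0$ and a compact set $\mathcal N$ of kernels that contains $N_\delta$ with probability at least $1-\eps$. As $n\to\infty$, the norm of $\Pi_n^\perp N\Pi_n^\perp$ tends to $0$ uniformly on $\mathcal N$. Choose $n_0$ so that \eqref{e:det} applies on $\mathcal N$ with $\theta=2m^2$ and $P\le\Pi_{n_0}^\perp$. Then choose $b$ so that $E=\{N\in\mathcal N,\ \|\Pi_{n_0}h\|\le b\}$ has probability at least $1-2\eps$.

With respect to the law of $\xi/m$, the law of $h+\xi/m$ restricted to $E$ has density
\[
L(y)=\E\big[\1_E\,e^{m^2(h,y)-m^2\|h\|^2/2}\big].
\]
Define $L_n$ in the same way with $\Pi_nh$ in place of $h$. It is the conditional expectation of $L$ given $\Pi_ny$. Therefore
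\[
\|L-L_n\|_2^2=\E\Big[\1_E\1_{E'}\,e^{m^2(\Pi_nh,\Pi_nh')}\big(e^{m^2(\Pi_n^\perp h,\Pi_n^\perp h')}-1\big)\Big].
\]
By \eqref{e:det}, the first factor is bounded in $L^2$ on $E\cap E'$, uniformly in $n\ge n_0$ and $\delta$. The second factor tends to $0$ in $L^2$ on this event as $n\to\infty$, uniformly in $\delta$.

So for large $n$, the laws of $h_\delta+\xi/m$ and $\Pi_nh_\delta+\xi/m$ are within $5\eps$ in total variation, for all $\delta$. The latter converge in total variation as $\delta\to0$, since $\Pi_nh_\delta$ is finite dimensional and converges in law. Hence the former are Cauchy, and their limit is their weak limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:mon}]
Since $V$ is convex, the law of $h$ satisfies the FKG lattice condition. Its conditional law given $h+\xi/m=y$ is obtained by reweighting with $e^{m^2(h,y)-m^2\|h\|^2/2}$. This is a product of single-site factors, so the lattice condition still holds. Replacing $y$ by $y+g$, with $g\ge0$, multiplies the weight by an increasing function of $h$. Hence $\varphi_\delta(y)=\P(F_\delta\mid h+\xi/m=y)$ satisfies $\varphi_\delta(y+g)\ge\varphi_\delta(y)$.

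Let $\mu$ be the law of $\Phi+\xi/m$, and let $\varphi^m$ be a weak-$*$ limit point of $\varphi_\delta$ in $L^\infty(\mu)$. By Lemma \ref{l:tv},
\[
\varphi^m(\Phi+\xi/m)=\P(F\mid\Phi+\xi/m)=\E[\ov F(\Phi)\mid\Phi+\xi/m].
\]
The measure $\mu$ is equivalent to its translate by $g$. So the inequality $\varphi^m(\cdot+g)\ge\varphi^m$ holds $\mu$-a.s.

As $m\to\infty$, the right-hand side of the display tends to $\ov F(\Phi)$ in $L^2$. This is clear for bounded continuous functions of $\Phi$, and follows in general by approximation. By absolute continuity, $\varphi^m(\Phi+g+\xi/m)\to\ov F(\Phi+g)$ in probability. The claim follows.
\end{proof}

Monotonicity means that a first moment controls the whole dependence on $\Phi$. Write $(\Phi,g)_\nabla=(\Phi,-\Delta g)$.

\begin{lemma}\label{l:infl}
Let $J$ be bounded and increasing, and let $g\in C_c^\infty(D)$ be non-negative. Then $I(g):=\E[(\Phi,g)_\nabla J(\Phi)]\ge0$. For all $K,s>0$,
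\[
\E\big[\1_{|(\Phi,g)_\nabla|\le K}\big(J(\Phi)-J(\Phi-sg)\big)\big]\le C\,I(g),
\]
where $C$ depends only on $K$, $s$ and $\|g\|_\nabla$. In particular, if $I(g)=0$, then $J$ is a.s.\ invariant under shifts by multiples of $g$.
\end{lemma}

\begin{proof}
Condition on the part of $\Phi$ orthogonal to $g$. Then $J$ is a non-decreasing function $j$ of the Gaussian variable $X=(\Phi,g)_\nabla$, which has variance $v=\|g\|_\nabla^2$ and density $p$. Integration by parts gives $\E[Xj(X)]=v\int p\,dj$. The left-hand side in the lemma is at most a constant times $dj([-K-sv,K])$, and $p$ is bounded below on this interval.
\end{proof}

\section{Convergence of the first passage sets}\label{s:fps}

Let $\cC$ be a $t$-exploration. Set $A^\delta=\cC\cap\ov D$. Let $M^\delta$ equal $h$ on $\cC$ and $t$ on $W$, and set $R^\delta=h-M^\delta$. Since $M^\delta=\E[h\mid\cC,h|_\cC]$, both $M^\delta$ and $R^\delta$ have bounded fourth moments on test functions. Let $(A,M,R)$ be a subsequential limit. Then $A$ is connected and contains $\partial D$, the distribution $t-M$ is a positive measure carried by $A$, and $\E[R\mid A,M]=0$.

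\begin{prop}\label{p:loc}
The set $A$ is local. The distribution $\Xi=\Phi_A-M$ is harmonic off $A$ and satisfies
\begin{equation}\label{e:cov}
\E[(R,f)(R,\psi)\mid A]=(f,G_A\psi)+\E[(\Xi,f)(\Xi,\psi)\mid A].
\end{equation}
If $\Xi=0$ a.s., then $A=\A^t$ and $M=\Phi_{\A^t}$.
\end{prop}

\begin{proof}
Let $U\subset D$ be a finite union of closed balls. The event $F_\delta=\{A^\delta\cap U=\emptyset\}$ is increasing. Take $g\ge0$ supported in the interior of $U$. On $F_\delta$ we have $M^\delta=t$ on $U$, so
\[
\E[\1_{F_\delta}(h,\Delta g)]=\E[\1_{F_\delta}(M^\delta,\Delta g)]=0 .
\]
Thus $\E[\ov F(\Phi)(\Phi,g)_\nabla]=0$. By Proposition \ref{p:mon} and Lemma \ref{l:infl}, $\ov F$ is invariant under shifts by $g$.

Now let $U$ increase so that its interior exhausts a given open set $U'$. Then $\1_F$ converges to $\1_{A\cap U'=\emptyset}$. So $\P(A\cap U'=\emptyset\mid\Phi)$ is invariant under shifts by non-negative elements of $C_c^\infty(U')$. These span a dense subspace of $H_0^1(U')$, and Lemma \ref{l:SS} shows that $A$ is local.

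Let $g$ be smooth. On the event that its support avoids $A$, we have $(\Phi^A,\Delta g)=(R,\Delta g)$. Given $A$, this variable is orthogonal to $M$, because $\E[R\mid A,M]=0$. By density, $\Phi^A$ is conditionally orthogonal to $M$. It is also conditionally orthogonal to $\Phi_A$, and hence to $\Xi$. Since $R=\Phi^A+\Xi$, we get \eqref{e:cov}. The last statement is the uniqueness in Theorem \ref{t:fps}.
\end{proof}

We call the exploration \emph{regular} if $\Xi=0$ in every subsequential limit. In that case $(A^\delta,M^\delta)\to(\A^t,\Phi_{\A^t})$ jointly with the field.

\begin{prop}\label{p:reg}
Under \eqref{G}, the exploration $\cC_t$ is regular for every positive $t\in\cH$.
\end{prop}

\begin{proof}
The sets $\cC_t$ are connected. By the Beurling estimate, the Green's functions of $W_t$ therefore converge to a multiple of $G_A$. So \eqref{G} and \eqref{e:cov} give $\E[(\Xi,\psi)^2\mid A]\le K'(\psi,G_A\psi)$ for all $\psi$. Apply this to $\psi=f+\Delta g$, with $g\in C_c^\infty(D\setminus A)$. Then $(\Xi,\psi)=(\Xi,f)$ by harmonicity. On the other hand, $(\psi,G_A\psi)=\|G_Af-g\|_\nabla^2$ can be made arbitrarily small.
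\end{proof}

\section{Convergence of the excursion decomposition}\label{s:exc}

In this section we prove the following.

\begin{prop}\label{p:exc}
Assume that $h_\delta\to\Phi$, that \emph{(S)} holds, and that $\cC_t$ is regular for all positive $t\in\cH$. Then the sign clusters converge to the excursion decomposition.
\end{prop}

We first show that each discrete cluster ends up inside a continuum one. The independence of the signs then forces equality. A \emph{positive path} is a path of $0$-open edges on which $h>0$.

\subsection{A two-step exploration}
Fix a positive $a\in\cH$. Reflect $h$ around $a$ on $W_a$, to obtain $\tilde h=2M^\delta-h$. The pair $(\tilde h,\cC_a)$ has the law of $(h,\cC_a)$. Keep the variables $Y_e$ on the edges inside $W_a$, which the exploration has not inspected. Resample the others from their conditional law given $(\tilde h,\cC_a)$. Let $\mathcal K$ be the set $\cC_{2a}$ of this new configuration.

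Then $\mathcal K\supset\cC_a$. The set $\mathcal K\setminus\cC_a$ is a union of components of the graph of positive $0$-open edges of $h$ in $W_a$, and each of these components has a vertex adjacent to $\cC_a$. By regularity at the levels $a$ and $2a$, the set $\mathcal K$ converges to
\[
\K^a(\Phi):=\A^{2a}\big(\Phi_{\A^a}-\Phi^{\A^a}\big).
\]
By (M1), this is also the limit of the analogous metric graph set. The latter consists of the first passage set of level $a$ and of all points joined to it by a path in $\{\phi>0\}$.

Fix $y$ and $r$ with $\ov B(y,10r)\subset D$, and write $B(u)=B(y,u)$. Let $0\le g\le1$ be smooth and radial around $y$. We take it equal to $0$ on $B(r)$ and outside $B(9r)$, equal to $1$ on $B(8r)\setminus B(2r)$, and strictly decreasing between the radii $8r$ and $9r$.

\begin{lemma}\label{l:trench}
Let $B'$ be a closed ball in the open annulus $B(6r)\setminus\ov B(2r)$. Let $\Gamma$ be empty or a polygonal arc in this annulus, disjoint from $B'$. Let $g_0\le g$ be smooth, equal to $-1$ near $\Gamma$, and equal to $g$ outside a sufficiently thin neighbourhood of $\Gamma$. With probability tending to $1$ as $a\to\infty$, the field $\Phi+2ag_0$ has the following properties:
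\[
\A^a\cap\ov B(6r)=\emptyset,\qquad\K^a\cap B'\ne\emptyset,\qquad\K^a\cap\Gamma=\emptyset .
\]
\end{lemma}

\begin{proof}
By (M1) it suffices to consider $\phi'=\phi+2ag_0$. By (M2), the following paths exist with probability tending to one, uniformly in the mesh.
\begin{itemize}
\item A path with $\phi<a/3$ from the boundary to the outer circle $\{g=0.3\}$, staying in $\{g<1/3\}$. On it $\phi'<a$.
\item A path with $\phi>-a/2$ in $\{g_0>1/4\}$, which makes a circuit in the outer annulus $\{1/4<g<0.29\}$ and then goes to $B'$. On it $\phi'>0$.
\item A circuit with $\phi>-a/2$ in $B(8r)\setminus B(7r)$. On it $\phi'>a$.
\item A circuit with $\phi<a$ around $\Gamma$, inside $\{g_0=-1\}$. On it $\phi'<0$.
\end{itemize}
The first two paths intersect, so the two-step set reaches $B'$. The third keeps the first passage set outside $B(7r)$. The fourth keeps positive paths away from $\Gamma$.
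\end{proof}

\begin{lemma}\label{l:arm}
Let $\rho<r$, and let $F_\delta$ be the event that a positive path joins $B(\rho)$ to the complement of $B(5r)$. On $F$, almost surely some $C_k$ with $\sigma_k=1$ meets both $\ov B(\rho)$ and $\partial B(r)$.
\end{lemma}

\begin{proof}
We first show that raising the field creates positive circuits. Let $Q$ be a closed rectangle in the open annulus $B(5r)\setminus\ov B(3r)$. Let $X_\delta$ be the event that a positive path crosses $Q$ lengthwise. Prolong the long sides of $Q$ slightly at one end and join them there, to form a U-shaped arc $\Gamma$. Take $B'$ inside the prolonged part.

Suppose that $\Phi$ has the three properties of Lemma \ref{l:trench}. Then for small $\delta$, the set $\mathcal K$ contains a positive path from outside $B(6r)$ to a small neighbourhood of $B'$, and this path avoids $\Gamma$. It must cross $Q$, so $\ov X(\Phi)=1$. By Proposition \ref{p:mon} and Lemma \ref{l:trench},
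\[
\E\,\ov X(\Phi+2ag)\ge\E\,\ov X(\Phi+2ag_0)\to1\qquad(a\to\infty).
\]
Let $O_\delta$ be the event that a positive circuit in $B(5r)$ surrounds $B(3r)$. Using four rectangles, we get $\E\,\ov O(\Phi+2ag)\to1$.

Let $E_a$ be the event, for $\Phi$, that $\A^a$ misses $\ov B(6r)$ and $\K^a$ meets $B(3r)$. On $E_a\cap O\cap F$ and for small $\delta$, a positive path in $\mathcal K$ crosses the circuit. By planarity, $\mathcal K$ then contains the circuit, and hence the path to $B(\rho)$. So, on $E_a$,
\[
\ov F\le\1_{\K^a\cap\ov B(\rho)\ne\emptyset}+1-\ov O .
\]
Evaluate this at $\Phi+2ag$. By Lemma \ref{l:trench} with $\Gamma=\emptyset$, the event $E_a$ then has probability tending to one. By Proposition \ref{p:mon}, $\ov F(\Phi)\le\ov F(\Phi+2ag)$.

Finally, suppose that $\Phi+2ag$ satisfies $E_a$ and that its set $\K^a$ meets $\ov B(\rho)$. On the metric graph, $\phi+2ag$ is then positive along a path from outside $B(6r)$ to a point at distance $o(1)$ from $B(\rho)$. Since $g=0$ on $B(r)$, part of this path lies in a positive cluster of $\phi$. By (M1), a positive $C_k$ meets $\ov B(\rho)$ and $\partial B(r)$. Letting $a\to\infty$, we see that $\ov F(\Phi)=0$ a.s.\ on the event that there is no such cluster.
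\end{proof}

\begin{lemma}\label{l:conf}
Almost surely, every Hausdorff limit $\beta$ of positive (resp.\ negative) sign clusters that meets $D$ and is not a point is contained in a positive (resp.\ negative) $C_k$.
\end{lemma}

\begin{proof}
Lemma \ref{l:arm} holds for all rational $y,r,\rho$ simultaneously. Take $z\in\beta\cap D$. Fix $r$ small compared with the diameter of $\beta$ and with $d(z,\partial D)$, and let $\rho\to0$. Only finitely many $C_k$ have diameter at least $r/2$, so $z$ belongs to a positive one, say $C$. The same $r$ works for all points of $\beta$ near $C$. As the $C_k$ are disjoint and compact, $\beta\cap C$ is open and closed in $\beta$. Since $\beta$ is connected, $\beta\subset C$.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Proposition \ref{p:exc}]
Define the \emph{size} of a cluster as the minimum of its diameter and of the largest distance from one of its points to $\partial D$. By unsigned data we mean $|h|$ and the $0$-open edges.

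\emph{Large clusters are few and stay apart.} Suppose that two sign clusters of size at least $\rho$ are within distance $\eps$ of each other. Choose such a pair using only unsigned data. With probability $1/2$ the two signs differ. By Lemma \ref{l:conf}, in the limit two different $C_k$ of diameter at least $\rho$ are then within distance $\eps$. This has probability tending to $0$ with $\eps$. Hence the number of clusters of size at least $\rho$ is tight, and their limits are disjoint.

\emph{The limiting decomposition.} Since the signs are i.i.d., $\E\sum\nu^\delta(f)^2=\E(h,f)^2$, where the sum is over all clusters. So the measures are tight. Order the clusters by size and pass to a subsequential limit. Let $(\hat C_j,\hat\nu_j,\hat\sigma_j)$ be the limits that have positive size. The $\hat C_j$ are disjoint. The $\hat\sigma_j$ are i.i.d.\ and independent of $(\hat C_j,\hat\nu_j)_j$.

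Let $f$ be bounded with compact support in $D$, and let $\rho$ be small. A cluster of size less than $\rho$ that charges $f$ lies in one of a family of squares $q$ of side $2\rho$ with bounded overlap. By (S), these clusters contribute at most
\[
C\sum_q\E(h,\1_q)^2\le C\,\E\iint_{|z-w|\le4\rho}|N_\delta|\le C\rho
\]
to the variance of $(h,f)$. Also, by (S), no mass accumulates on a given line. Using the fourth moment bound, we conclude that
\begin{equation}\label{e:sum}
(\Phi,f)=\sum_j\hat\sigma_j\hat\nu_j(f),\qquad\E\sum_j\hat\nu_j(f)^2=(f,G_Df),
\end{equation}
whenever $f$ is continuous with compact support, or is such a function times the indicator of a square.

\emph{The measures are restrictions.} By Lemma \ref{l:conf}, each $\hat C_j$ lies in some $C_k$ with $\sigma_k=\hat\sigma_j$. We claim that
\begin{equation}\label{e:restr}
\hat\nu_j=\nu_k|_{\hat C_j}.
\end{equation}
Let $f\ge0$ be continuous with compact support. Let $S_\eps$ be the union of the closed dyadic squares of side $\eps$ that meet $\hat C_j$. We compute the limit of $(\Phi,f\1_{S_\eps})$ in two ways.

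In \eqref{e:sum}, the terms with $i\ne j$ have conditional variance $\sum_{i\neq j}\hat\nu_i(f\1_{S_\eps})^2$. This tends to $0$ by disjointness and dominated convergence. So the limit in probability is $\hat\sigma_j\hat\nu_j(f)$.

Next, work on the event $C_k\subset\mathbb B_m$. By Theorem \ref{t:exc}, $(\Phi_{\mathbb B_m},f\1_{S_\eps})\to\sigma_k\nu_k(f\1_{\hat C_j})$. The set $S_\eps$ may depend on $\Phi^{\mathbb B_m}$, so for this field we use absolute values:
\[
|(\Phi^{\mathbb B_m},f\1_{S_\eps})|\le\sum_{q\cap\mathbb B_m\ne\emptyset}|(\Phi^{\mathbb B_m},f\1_q)| ,
\]
where $q$ runs over the dyadic squares of side $\eps$. The holes of $\mathbb B_m$ are simply connected. So, by the Koebe estimate, each term has conditional variance $O(\eps^4)$. The conditional mean of the sum is thus at most a constant times the area of the $2\eps$-neighbourhood of $\mathbb B_m$, which tends to $0$. This proves \eqref{e:restr}.

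\emph{Conclusion.} By \eqref{e:restr} and disjointness, for $f\ge0$ and every $k$,
\[
\sum_{j:\hat C_j\subset C_k}\hat\nu_j(f)^2\le\nu_k(f)^2 .
\]
Summed over $k$, both sides have expectation $(f,G_Df)$. So equality holds a.s.\ for all $k$ and for a countable family of $f$. Taking $f$ positive on $C_k$, we find a single $j$ with $\hat\nu_j=\nu_k$. Then $\hat C_j$ contains the support $C_k$ of $\nu_k$, and so equals it. By disjointness, no other $\hat C_i$ lies in $C_k$.

Thus every subsequential limit is the excursion decomposition of $\Phi$, up to labelling. As this decomposition is a function of $\Phi$, the convergence holds in probability in any coupling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Combine Propositions \ref{p:loc}, \ref{p:reg} and \ref{p:exc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:GL}]
Given the exploration, $s=h-t$ has on $W_t$ the weight $e^{-V(s_u-s_v)}$ for each inner edge. Each boundary edge has a weight $e^{-V(\alpha+|s_v|)}$, for some $\alpha\ge0$. The law of $h$ on $\Lambda$ is of the same form, with $\alpha=0$.

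If $V(s)-\kappa s^2/2$ is convex, then this measure is even, and log-concave with respect to a discrete GFF on $W_t$. The Brascamp--Lieb inequality \cite{BL} bounds the variance under every linear tilt, which gives \eqref{G}.

Now let $\cH=c\Z$ and $V(s)=\beta s^2/2$. The boundary weight is proportional to $e^{-V(s)}e^{-\beta\alpha|s|}$, and $e^{-\beta\alpha|s|}$ is a mixture of functions $e^{-ms^2}$ with $m\ge0$. So the law is a mixture of centred lattice Gaussians, whose precision matrices $P$ dominate $\beta$ times the Dirichlet Laplacian. By Poisson summation, each satisfies $\E e^{f\cdot s}\le e^{f\cdot P^{-1}f/2}$. This gives \eqref{G}.

For the potentials in the last statement, convergence to a multiple of the GFF is Miller's central limit theorem \cite{Mil1}, with zero tilt and zero boundary values.
\end{proof}

\section{Lipschitz functions and the loop $O(2)$ model}\label{s:lip}

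We now prove Theorem \ref{t:lip}. The difficulty is the regularity of $\cC_t$. We have to exclude that an inner loop sticks to the rough boundary of $W_t$. We first treat half-integer levels, where known circuit estimates apply. We then use these levels to show that two nested loops touch at only countably many points.

Write $\P_\Lambda$ for the law of $H$. Given the loops, $H=\sum_\ell\sigma_\ell\1_{\ell^\circ}$, where $\ell^\circ$ is the interior of $\ell$ and the signs $\sigma_\ell$ are i.i.d. Given a loop and everything outside it, the inner loops have law $\P_{\Lambda'}$ for some $\Lambda'$ with connected complement. For an integer $n\ge1$, the set $\cC_{nc}$ consists of the vertices joined to $\Lambda^c$ by a path with $H\le n-1$. Its complement is the interior of the outermost loops of inner height $n$.

\subsection{A priori estimates}
We use the representation of \cite{GL}. A \emph{cell} now means an upward triangle of the lattice. Each edge lies in exactly one cell. A cell has weight $1$ if $H$ is constant on it, and $x^2$ otherwise. Attach to each cell an independent uniform variable $Y$. Call the cell \emph{cut at level} $n+\frac12$ if its heights lie in $\{n,n+1\}$, and either they are not all equal or $Y\le x^2$.

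A cut cell has weight $x^2$ for every choice of heights in $\{n,n+1\}$. An uncut cell lies on one side of the level. So the weight is unchanged when one reflects around $n+\frac12$ a cluster of vertices joined through uncut cells. The cells form a triangular lattice, so a circuit of cut cells blocks these clusters.

For a finite $W$ with connected complement, let $\P^f_W$ be the law on $W$ obtained by declaring that all cells not contained in $W$ are cut at level $\frac12$. Call a cell \emph{plus} if it is cut at a level in $\frac12+4\Z$. Under $\P^f_W$, a connected set of plus cells that reaches $W^c$ is cut at level $\frac12$ throughout.

\begin{thm}[\cite{GL}, see also {\cite[Section 2]{OAI1}}]\label{t:circ}
There are $\alpha,p,C>0$ with the following property. For $r'\ge2r\ge C\delta$ and any $y$, a circuit of plus cells in $B(y,r')$ surrounds $B(y,r)$ with probability at least $\max(p,1-C(r/r')^\alpha)$. This holds under every $\P^f_W$, and under $\P_\Lambda$ if $B(y,2r')$ does not meet $\Lambda^c$. Under $\P^f_W$, the plus cells are positively associated.
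\end{thm}

For $r'=2r$ and the least favourable boundary condition, this is the circuit estimate \cite[(55)]{GL}. The comparison of boundary conditions in \cite[Section 2]{OAI1} allows one to apply it in concentric annuli, from the outside in.

A plus circuit blocks every loop across which the indicator of $H\in\{0,1\}+4\Z$ changes. The symmetry $H\mapsto-H$ takes care of the other loops. So, in the bulk,
\begin{equation}\label{e:onearm}
\P_\Lambda\big(\text{some loop crosses }B(y,r')\setminus B(y,r)\big)\le C((r+\delta)/r')^\alpha .
\end{equation}

\begin{lemma}\label{l:nest}
Let $N(z,\rho)$ be the number of loops that surround $z$ and are not contained in $B(z,\rho)$. Let $d(z)=d(z,\Lambda^c)+\delta$. For every $\Lambda$ with connected complement and every $q\geq1$,
\[
\E N(z,\rho)^q\le C_q\log^q(2+d(z)/\rho).
\]
\end{lemma}

\begin{proof}
Write $d=d(z)$. At most $Cd/\delta$ loops surround $z$, so we may assume that $d/\delta$ is large. Apply Theorem \ref{t:circ} to a bounded number of annuli along a segment from $z$ to $\Lambda^c$. Under $\P^f_\Lambda$, with probability at least some $p'>0$, a path with $H\le1$ joins $\Lambda^c$ to a circuit with $H\le1$ that surrounds $z$ in $B(z,d/3)$.

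This event is decreasing. The density of $\P^f_\Lambda$ with respect to $\P_\Lambda$ is increasing: it vanishes if some boundary height is $-1$, and otherwise it is proportional to a factor $x^{-2}$ for each boundary cell containing a height $1$. By FKG, the event has probability at least $p'$ under $\P_\Lambda$ too.

On this event, the first loop of inner height $2$ around $z$, if any, lies in $B(z,d/3)$. The successive heights around $z$ form a simple random walk independent of the loops. So for a large constant $n_0$, with probability at least $p'/2$, the $n_0$-th loop around $z$ is absent or lies in $B(z,d/3)$. Iterating inside this loop, we see that $N(z,\rho)/n_0$ is dominated by a sum of at most $C\log(2+d/\rho)$ independent geometric variables.
\end{proof}

Let $N_\delta(z,w)$ be $c^2$ times the number of loops surrounding both $z$ and $w$. Given the loops, the inequality in (S) follows from $\cosh u\le e^{u^2/2}$. By Lemma \ref{l:nest}, $\E\|N_\delta\|_{L^4}^4$ is bounded. If $N_\delta(z,w)\ne N_\delta(z',w)$, then a loop surrounding $w$ passes between $z$ and $z'$. So \eqref{e:onearm} and the Kolmogorov--Riesz criterion give tightness in $L^2$. Thus (S) holds.

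By Khintchine's inequality and Lemma \ref{l:nest}, we also have
\begin{equation}\label{e:mom}
\big(\E(H,f)^4\big)^{1/2}\le C\iint|f(z)f(w)|\log\Big(2+\frac{d(z)}{|z-w|}\Big)dz\,dw .
\end{equation}
The same bound holds for $H-\frac12$ under $\P^f_W$, with $d(z)=d(z,W^c)+\delta$. Indeed, extend $H$ by zero and condition on the loops adjacent to $W^c$. These contribute a function with values in $\{0,1\}$, and the other loops have law $\P_{\Lambda'}$ for some $\Lambda'\subset W$ with connected complement.

\subsection{Half-integer levels}
For $t=(n+\frac12)c$ with $n\ge0$, let $\cC_t$ consist of $\Lambda^c$ and the vertices joined to it through cells that are not cut at level $n+\frac12$. This set decreases with $H$. Given $(\cC_t,h|_{\cC_t})$, the field $H-n$ has law $\P^f_W$ on its complement $W$. So $\cC_t$ is a $t$-exploration. One checks directly that $\cC_t\subset\cC_{t+c/2}$ for all positive $t\in\frac c2\Z$.

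\begin{lemma}\label{l:half}
These explorations are regular.
\end{lemma}

\begin{proof}
Fix a bounded $f$. Let $y$ be within distance $2\eta$ of $\cC_t$. Let $\psi$ be supported in $B(y,\eta)$, with $|\psi|\le\eta^{-2}$. Put $\rho=\sqrt\eta$ and $f_1=f\1_{B(y,2\rho)}$. We work conditionally on the exploration, with $\delta\le\eta$.

By \eqref{e:mom}, the variables $(R^\delta,\psi)$ and $(R^\delta,f-f_1)$ are bounded in $L^4$, and $(R^\delta,f_1)$ is $O(\rho^2)$ in $L^2$. By Theorem \ref{t:circ}, outside an event of probability $O(\eta^{\alpha/2})$, a plus circuit in $B(y,\rho)$ surrounds $B(y,3\eta)$. This circuit reaches $W^c$, so it is cut at the level of the exploration. Hence no cluster of uncut cells joins the supports of $\psi$ and $f-f_1$. On the event that there is no such cluster, reflecting the clusters that meet the support of $\psi$ shows that $(R^\delta,\psi)(R^\delta,f-f_1)$ has mean zero. By H\"older's inequality, the conditional mean of $(R^\delta,f)(R^\delta,\psi)$ tends to $0$ with $\eta$, uniformly in everything else.

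Pass to the limit, and set $v=\E[(\Xi,f)\,\Xi\mid A]$. By the Beurling estimate, $G_Af$ tends to $0$ uniformly near $A$. So \eqref{e:cov} shows that $(v,\psi)\to0$ as $\eta\to0$, uniformly over such $\psi$ with $y\in A$. The distribution $v$ is harmonic off $A$. By the mean value property it tends to $0$ at $A$, and so it vanishes off $A$. Its mollifications then tend to $0$ uniformly, so $v=0$. Finally, $(v,f)=\E[(\Xi,f)^2\mid A]$.
\end{proof}

\subsection{Counting pivotal points}
Set $r_j=20^{-j}$ and $\mathcal Z_j=\frac12r_j\Z^2$. Let $z_j(y)$ be a point of $\mathcal Z_j$ nearest to $y$. Fix a smooth $0\le g\le1$, supported in $\{1<|z|<5\}$ and equal to $1$ on $\{2\le|z|\le4\}$. For a ball $B=B(z,r_j)$ with $z\in\mathcal Z_j$, let $g_B=g((\cdot-z)/r_j)$. The norm $\|g_B\|_\nabla$ does not depend on $B$.

Given $a,b,K>0$, put $s=a+b+5K$. Call $B$ \emph{good} if $|(\Phi,g_B)_\nabla|\le K$ and
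\begin{equation}\label{e:good}
\A^a(\Phi)\cap\ov B\ne\emptyset\quad\Longrightarrow\quad\A^b(sg_B-\Phi)\cap\ov B=\emptyset .
\end{equation}
In words, near a point of $\A^a$, lowering the field by a fixed amount creates a deep hole.

\begin{lemma}\label{l:good}
Let $S\subset D$ be compact and $K$ large. Almost surely, for all large $n$ and all $y\in S$, at least half of the balls $B(z_j(y),r_j)$, $n\le j<2n$, are good.
\end{lemma}

\begin{proof}
For $B=B(z,r)$, consider the annulus $T=B(z,5r)\setminus\ov B$ and its middle part $T'=\{2r\le|\cdot-z|\le4r\}$. Decompose $\phi=\phi^T+u$, where $\phi^T$ is a zero boundary field in $T$ and $u$ is harmonic in $T$. Consider three conditions.
\begin{enumerate}
\item $T'$ contains a circuit around $B$ with $\phi^T>-K$, and another with $\phi^T<K$.
\item The harmonic part of $\Phi$ in $T$ oscillates by less than $K$ on $T'$.
\item $|(\Phi,g_B)_\nabla|\le K$.
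\end{enumerate}
Suppose they hold, and that a path in $\{\phi\le a\}$ crosses $T'$. It meets the first circuit, so $u\le a+2K+o(1)$ on $T'$ as the mesh tends to $0$. Then $\phi-sg_B<-b$ on the second circuit. By (M1), the probability that (1)--(3) hold but $B$ is not good tends to $0$ with the mesh.

As $y$ ranges over $S$, there are at most $C^n$ sequences $(z_j(y))_{n\le j<2n}$. Along each of them the annuli $T_j$ are disjoint. So the events (1) are independent, and so are the events (3). Their probabilities tend to one as $K\to\infty$, uniformly in $j$, by (M2) and scaling.

For (2), the oscillation is at most $C\|L_j\Phi\|$. Here $L_j\Phi$ is the harmonic part minus its mean, in the normalized $L^2$ space of a slightly larger annulus than $T_j'$. We have $\E\|L_j\Phi\|^2\le C$. By the Dirichlet principle and the Poincar\'e inequality, we also have $\|L_jf\|^2\le C\int_{T_j}|\nabla f|^2$. Hence $\sum_j\|L_j\Phi\|^2$ is a Gaussian quadratic form with bounded operator norm and mean $O(n)$. It follows that $\E\exp(\theta\sum_j\|L_j\Phi\|^2)\le e^{Cn}$ for some $\theta>0$.

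For large $K$, a union bound now gives the following. With probability at least $1-e^{-n}$, each condition fails at most $n/6$ times along every sequence. Let the mesh tend to $0$, and apply the Borel--Cantelli lemma.
\end{proof}

Let $n\ge1$, and let $\Gamma_\delta$ be a deterministic family of connected sets of vertices. Call $\gamma\in\Gamma_\delta$ \emph{high} if $H\ge n$ on $\gamma$, and $\gamma$ is joined to $\Lambda^c$ by a path with $H\ge0$. Let $F_\delta$ be the event that a high set exists, and $F^B_\delta$ the event that some high set avoids $B$. Both are increasing. In the limit, call $y\in D$ \emph{pivotal} if $y$ belongs to the limit of $\cC_{nc}$, the event $F$ occurs, and $F^B$ fails for all the balls $B=B(z_j(y),r_j)$.

\begin{prop}\label{p:piv}
Almost surely there are at most countably many pivotal points.
\end{prop}

\begin{proof}
Take $a=(n+\frac12)c$ and $b=\frac32c$. By Lemma \ref{l:half}, pivotal points lie in $\A^a$. High sets lie in the exploration $\cC_b$ of the field $-h$. So, by Lemma \ref{l:half} again, $\ov F=\ov{F^B}$ on the event that $\A^b(-\Phi)$ misses $\ov B$.

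Suppose that $B$ is good and meets $\A^a$. By \eqref{e:good} and Proposition \ref{p:mon},
\[
\ov F(\Phi-sg_B)=\ov{F^B}(\Phi-sg_B)\le\ov{F^B}(\Phi).
\]
Therefore $\P(F\setminus F^B\mid\Phi)\le\ov F(\Phi)-\ov F(\Phi-sg_B)$. Let $P_B$ be the event that $B$ is good, $B$ meets $\A^a$, and $F\setminus F^B$ occurs. Lemma \ref{l:infl}, applied to $\ov F$, gives $\P(P_B)\le C\,I(g_B)$.

Fix a compact $S\subset D$, and a non-negative $\chi\in C_c^\infty(D)$ equal to $1$ near $S$. For large $j$, the functions $g_B$ of the balls of radius $r_j$ that meet $S$ sum to at most $C\chi$. Since $I$ is linear and non-negative on non-negative functions,
\[
\sum_B\P(P_B)\le C\,I(\chi)\le C\|\chi\|_\nabla .
\]
This bound does not depend on $j$. Now average it over $m\le j<2m$. By Lemma \ref{l:good}, each pivotal point of $S$ contributes at least $1/2$ to the average number of events $P_B$, once $m$ is large. By Fatou's lemma, the expected number of pivotal points in $S$ is finite.
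\end{proof}

The \emph{filling} of a set is the complement of the unbounded component of its complement.

\begin{lemma}\label{l:contact}
Fix a closed ball $U\subset D$ and $n\ge1$. Almost surely, the limits of the $n$-th and $(n+1)$-th loops surrounding $U$ have at most countably many common points in $D$.
\end{lemma}

\begin{proof}
The statement concerns unsigned loops, and the number of loops surrounding $U$ is tight by Lemma \ref{l:nest}. So it suffices to prove it on the event that the first $n$ of these loops have sign $+$ and all the others have sign $-$.

Let $\Gamma_\delta$ consist of the connected sets whose filling contains $U$. The inner boundary of the $n$-th loop is high. Conversely, a high set lies inside a loop of inner height $n$ that surrounds $U$, and this can only be the $n$-th loop. It cannot meet the inner boundary of the $(n+1)$-th loop, where $H=n-1$. Nor can it lie inside that loop, since no further loop around $U$ has inner height $n$. So it separates the two loops, and meets every ball that meets both. The $n$-th loop borders $\cC_{nc}$. Hence every common limit point in $D$ is pivotal.
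\end{proof}

\subsection{Integer levels}

\begin{prop}\label{p:int}
For every integer $n\ge1$, the exploration $\cC_{nc}$ is regular.
\end{prop}

\begin{proof}
By Lemma \ref{l:half}, the limit $A$ satisfies $\A^{(n-1/2)c}\subset A\subset\A^{(n+1/2)c}$. So $A$ has zero area, and $\partial D$ has zero harmonic measure seen from its holes. Call a loop \emph{inner} if it lies strictly inside an outermost loop of inner height $n$. Given the exploration and the inner loops,
\begin{equation}\label{e:inner}
(R^\delta,f)(R^\delta,\psi)\quad\text{has conditional mean}\quad c^2\sum_{\ell\text{ inner}}\int_{\ell^\circ}f\int_{\ell^\circ}\psi .
\end{equation}

Fix $w\in D$ and $d>0$, and work on the event $d(w,A)>d$. Let $f$ be a radial probability density on $U=\ov B(w,\eps)$, with $\eps<d/8$. Then $(\Xi,f)=\Xi(w)$. Run a Brownian motion from $w$ until it is at distance $\eta$ from $A$, and add a uniform point of $B(0,\eta/2)$. Let $\mu_\eta$ be the density of the result. By harmonicity and \eqref{e:cov},
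\[
\E[\Xi(w)^2\mid A]\le\E[(R,f)(R,\mu_\eta)\mid A].
\]

For small $\eta$, only loops of diameter at least $d/2$ contribute to \eqref{e:inner} with $\psi=\mu_\eta$. Let $E_\delta$ be the event that such a loop meets $U$. Outside $E_\delta$, all contributing loops surround $U$. They then lie in the filling $Z_\delta$ of the largest inner loop surrounding $U$. Put $N_f=\int f(w')N(w',d/4)\,dw'$. By Lemma \ref{l:nest}, it is bounded in $L^2$, uniformly in $\eps$ and $\delta$. In the limit,
\[
\E[\Xi(w)^2\mid A]\le c^2\,\E\big[N_f\,(\mu_\eta(Z)+\1_E)\mid A\big].
\]

A point of $Z\cap A$ is a common limit point of two consecutive loops surrounding $U$. By Lemma \ref{l:contact}, $Z\cap A\cap D$ is countable. As $\eta\to0$, the measure $\mu_\eta$ tends to harmonic measure on $A$, which has no atoms and does not charge $\partial D$. So $\mu_\eta(Z)\to0$. Moreover, $\P(E)\to0$ as $\eps\to0$, by \eqref{e:onearm}. Thus $\Xi=0$ off $A$.

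Finally, take any smooth $f\ge0$. By \eqref{e:inner}, the distribution $\E[(R,f)R\mid A]$ is non-negative and dominated by $\E[Nf\mid A]$, where $N$ is the limit of $N_\delta$. So it is a function. By \eqref{e:cov}, $\E[(\Xi,f)\,\Xi\mid A]$ is a function too. It vanishes off $A$, which has zero area. Hence $\Xi=0$.
\end{proof}

\subsection{The height gap and CLE$_4$}

\begin{proof}[Proof of Theorem \ref{t:lip}]
Part (1) follows from Propositions \ref{p:exc} and \ref{p:int}.

Let $O$ be a hole of $\A^c$. By regularity, its compact subsets are eventually inside a single loop $\ell_\delta$ of inner height $1$, and every point of $\partial O$ is a limit of points of $\ell_\delta$. This loop borders a positive sign cluster. By Lemma \ref{l:conf}, $\partial O$ lies in some $C_k$, and so it does not touch $\partial D$. By Theorem \ref{t:tvs}, $c\ge2\lambda$.

The outermost loop around a point is the larger of the outermost loops of inner heights $1$ and $-1$ around it. So, by Theorem \ref{t:tvs}, each hole of $\A_{-c,c}$ is eventually inside an outermost loop whose sign is that of its label. Conversely, an open ball that is inside an outermost loop for arbitrarily small $\delta$ lies in a hole of $\A_{-c,c}$.

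We claim that different holes belong to different loops. Otherwise there are closed balls $U_1,U_2$ which, with positive probability, lie in different holes $O_1,O_2$ but inside the same outermost loop $\ell_\delta$. By symmetry we may take its sign to be $+$. Use $n=1$, and let $\Gamma_\delta$ consist of the connected sets whose filling contains $U_1\cup U_2$. The inner boundary of $\ell_\delta$ is high, and every high set lies inside $\ell_\delta$.

Let $p_i$ be a point of $\ell_\delta$ nearest to the centre of $U_i$. The segment from this centre to $p_i$ has its limit in $\ov O_i$. The points $p_1,p_2$ split $\ell_\delta$ into two arcs. In the filling of $\ell_\delta$, the points equidistant from the two arcs contain a continuum joining $p_1$ to $p_2$. Let $\beta$ be a Hausdorff limit of these continua. It meets both $\ov O_1$ and $\ov O_2$.

Take $y\in\beta\cap D$ outside all the closed holes, and approximate it by equidistant points. Their distance to $\ell_\delta$ tends to $0$. So the two shortest segments to the arcs form a crosscut, of vanishing diameter, that separates $U_1$ from $U_2$ inside $\ell_\delta$. Every high set meets this crosscut. Hence $y$ is pivotal.

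By Proposition \ref{p:piv}, the continuum $\beta$ is covered by countably many disjoint closed sets: the closed holes, $\partial D$, and single points. By Sierpi\'nski's theorem it lies in just one of them. This contradiction proves the claim.

The set $\A_{-c,c}$ is determined by the limit of the unsigned loops. By the claim, the labels of its holes are the signs of distinct loops, so they are independent given this set. Theorem \ref{t:tvs} gives $c=2\lambda$, which is part (2).

For part (3), let $C_k$ be outermost, say positive, and let $O$ be the hole of $\A_{-2\lambda,2\lambda}$ bounded by its outer boundary. Let $\ell_\delta$ be the corresponding outermost loop. We saw that the limit of $\ell_\delta$ contains $\partial O$. So, by part (1), the sign cluster bordering $\ell_\delta$ from the inside is $C_k^\delta$. Since $\ell_\delta$ also borders $\cC_c$, its limit lies in $C_k\cap\A^{2\lambda}=\partial O$. Any non-outermost $C_j$ is a compact subset of such a hole $O$. Hence $C_j^\delta$ is eventually surrounded by $\ell_\delta$, and is not outermost.
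\end{proof}

\section{Further comments}\label{s:further}

The convergence proved here has three limitations. First, it is in the Hausdorff distance, as in \cite{Lup2,ALS3}; we do not prove that the loops converge as parametrized curves. Second, we do not exclude macroscopic clusters that collapse entirely onto $\partial D$. Third, in the setting of Theorem \ref{t:main} we do not prove that the outer boundaries of the clusters converge.

Condition \eqref{G} is used only to obtain (S) and the regularity of the explorations. Section \ref{s:lip} shows that circuit estimates can replace it. It would be interesting to know whether, for an arbitrary even convex potential, convergence of the field alone is enough.

\end{document}
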